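\documentclass[reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Torus}{\mathbb{T}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\U}{\mathbf{U}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\mb}{\bar\mu}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}

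\begin{document}
\title{Nonlinear stability of compressible Couette flow\\ beyond the shock formation threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Couette flow for the 2-D isentropic compressible Navier--Stokes equations on $\Torus\times\R$ with small viscosity $\mu$. Stability was known for Sobolev perturbations of size $\mu$. Perturbations much larger than $\mu^{5/6}$ generate sound waves that break into shocks before enhanced dissipation takes effect. We prove that the flow survives these shocks. For some $\delta>0$, every Sobolev perturbation of size $\mu^{5/6-\delta}$ gives a global solution that stays close to the Couette flow, and its non-zero modes decay like $e^{-c\mu^{1/3}t}$. No symmetry or localization is assumed, and the Mach number is arbitrary.

We also describe the solution during the shock stage by two viscous Burgers waves, and show that the time integral of its Lipschitz norm can be a negative power of $\mu$. The main tool is a new energy for the anti-derivative of the error. It is an integral of resolvents of an operator containing the shock profile, and it needs only a one-sided bound on the gradient of that profile.
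\end{abstract}

\section{Introduction}

A viscous barotropic gas on $\Torus\times\R$, $\Torus=\R/\mathbb Z$, with density $\rho$ and velocity $u$ obeys
\begin{equation}\label{NS}
\p_t\rho+\dv(\rho u)=0,\qquad \rho(\p_tu+u\cdot\nabla u)+M^{-2}\nabla P(\rho)=\mu\Delta u+(\lambda+\mu)\nabla\dv u .
\end{equation}
The Mach number $M>0$ is fixed, $P$ is smooth near $1$ with $P'(1)=1$, and $0\le\lambda+\mu\le C_0\mu$. The Couette flow $\rho=1$, $u=(y,0)$ is a steady solution, and $1/\mu$ is its Reynolds number.

The transition threshold problem \cite{TTRD} asks for the smallest $\alpha$ such that perturbations of size $\mu^\alpha$ cannot destroy the laminar flow. For incompressible fluids and Sobolev data, stability is known in 2-D with $\alpha=1/2$ \cite{BVW} and $\alpha=1/3$ \cite{MZ}, and in 3-D with $\alpha=3/2$ \cite{BGM} and $\alpha=1$ \cite{WZ}.

For gases, Kagei \cite{Ka} treated small Reynolds and Mach numbers. The linear theory at high Reynolds number is due to Antonelli, Dolce and Marcati \cite{ADM} in 2-D and to Zeng, Zhang and Zi \cite{ZZZ} in 3-D. Huang, Li and Xu \cite{HLX} proved the first nonlinear result, for $\alpha>11/3$. Li, Wang and Zhang \cite{LWZ} reached $\alpha=1$ in $H^4$, which is the best exponent we know of in the literature. In 3-D, $\alpha=3/2$ was obtained in \cite{LWXZ}. The formal analysis in \cite{LWZ} indicates that energy estimates need $\alpha\ge5/6$, and suggests that $\alpha=1$ is optimal.

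There is a physical obstacle at $5/6$. The shear tilts a sound wave of initial size $\epsilon$, so that at time $t$ it has amplitude $\epsilon t^{1/2}$ and wavelength $1/t$. Such a wave breaks at $t\approx\epsilon^{-2/5}$, whereas viscosity acts at $t\approx\mu^{-1/3}$. For $\epsilon\gg\mu^{5/6}$ the breaking comes first, and the flow fills with weak shocks. Their Burgers dynamics is known at a formal level in the theory of accretion discs \cite{GR,HP}. In this regime the Gr\"onwall factor $\exp\int\|\nabla(\rho,u-(y,0))\|_{L^\infty}dt$ of the energy method is larger than every power of $1/\mu$. Multidimensional viscous shocks have been studied at small viscosity near a given front on a bounded time interval \cite{GMWZ}, and near a planar shock \cite{CCVW}. Here the shocks arise from smooth data, and the solution must be followed for all time.

We show that shock formation does not cause transition: \emph{the stability threshold exponent is strictly less than $5/6$} (Theorem \ref{MT}). Theorem \ref{MT2} describes the shock stage and shows that the obstacle above is really present in the range we cover.

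The proof proceeds as follows. Until shortly before the breaking time, the solution is nearly linear. A normal form \cite{Sh} then removes the interactions between different wave families. As in weakly nonlinear geometric optics \cite{HK}, two Burgers equations remain. Oleinik's inequality \cite{Ol} bounds their gradients from one side by $C/t$. This is the sign needed in an $L^2$ estimate for the anti-derivative of the error \cite{Go,MN,Ta}. Anti-derivatives and Burgers waves were applied to the zero mode in \cite{HLX}; we apply them to the non-zero modes.

The anti-derivative estimate is, however, destroyed by the shear, which amplifies waves leaning against it. The usual remedy is a Fourier multiplier \cite{BGM,ADM}, but its commutator with a shock is as large as the full gradient. Our new ingredient is the energy \eqref{F}, modelled on the resolvent formula for the square root of an operator. Each resolvent in it sees the shock with the favourable sign, and their integral is neutral for the shear. After the shocks have decayed, the zero mode may steepen in turn. By then the non-zero modes are exponentially small, and the growth it can cause is too weak to revive them.

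\medskip\noindent\textbf{Notations.}
\begin{itemize}
\item $\mathring f$ is the average of $f$ in $x$, and $f_{\neq}=f-\mathring f$. We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the $L^2$ norm and inner product.
\item We set
\[
T=\mu^{-1/3},\quad B=\mu^{-\delta},\quad G=\mu^{-\gamma},\qquad t_1=T/B^3,\quad t_2=T\log T,\quad t_3=BT .
\]
Constants $c$, $C$ and those in $\lesssim$, $\approx$ may depend on $M,P,C_0$, but not on $\mu,t,\delta,\gamma$. The exponent in $G^C$ is always absolute. We choose $\gamma$ small, then $\delta\ll\gamma$, then $\mu$ small. Thus powers of $G$ are negligible against powers of $T$, and $B^C$ is negligible against powers of $G$.
\item Let $X=x-ty$, $Y=y$. We denote by $\hat f(t,\zeta)$, $\zeta=(k,\eta)$, the Fourier transform in $(X,Y)$, and by $\mathcal H^n$ the Sobolev space in these variables. The symbols $\nabla$ and $H^n$ refer to $(x,y)$. A dot is the time derivative at fixed $(X,Y)$ or $\zeta$, so $\dot f=\p_tf+y\p_xf$.
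\item Functions of $\zeta$ are identified with Fourier multipliers. We use
\[
\xi=\eta-kt,\quad \ell=(k^2+\xi^2)^{1/2},\quad \theta=k/\xi,\quad \tau=\xi/k,\quad J=1+\ell/T,
\]
with $\tau=\infty$ for $k=0$. Then $\p_y=i\xi$, $\dot\theta=\theta^2$ and $\dot\tau=-1$.
\item $\chi_0$ is a smooth cutoff, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.
\end{itemize}

Section 2 constructs the ansatz and states the results. Section 3 reduces the problem to a perturbation of the Burgers waves, and Section 4 proves their stability. Section 5 treats large times. Section 6 contains the bounds on high derivatives.

\section{Ansatz and main results}
\subsection{The perturbation system}

Replacing $(x,y,u)$ by $M(x,y,u)$ reduces us to $M=1$ with period $M$, and multiplies the viscosities by $M^2$. This affects only constants, and we work with the rescaled problem. Non-zero wave numbers satisfy $|k|\gtrsim1$. Put
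\[
\rho=1+\phi,\quad u=(y,0)+\psi,\quad \mb=2\mu+\lambda,\quad \mathcal V=\mu\Delta+(\lambda+\mu)\nabla\dv,\quad \Gamma=1+\tfrac12P''(1).
\]
Write $\rho^{-1}\nabla P=\nabla(\phi+\mathsf h(\phi))$, where $\mathsf h(\phi)=(\Gamma-\frac32)\phi^2+O(\phi^3)$. Then
\begin{equation}\label{pert}
\dot\phi+\dv\psi=-\dv(\phi\psi),\qquad
\dot\psi+\psi_2\mathbf e_1+\nabla\phi-\mathcal V\psi=-\psi\cdot\nabla\psi-\nabla\mathsf h(\phi)-\tfrac\phi\rho\mathcal V\psi .
\end{equation}

Let $d=\dv\psi$ and $\omega=\p_x\psi_2-\p_y\psi_1$. The perturbation of the potential vorticity is $q=(\omega+\phi)/\rho$, so that $\omega=q-\phi+\phi q$. The lift-up effect acts on the part $V(t,y)$ of $\mathring\psi_1$ with frequencies $|\eta|\le1$. We separate it by writing $\psi=V\mathbf e_1+\tilde\psi$. With $V'=\p_yV$ and $(a_1,a_2)^\perp=(-a_2,a_1)$, we have
\begin{equation}\label{pdq}
\begin{aligned}
&\dot\phi+d=-V\p_x\phi+N_\phi,\qquad\qquad \dot q-\mu\Delta(q-\phi)=-V\p_xq+N_q,\\
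&\dot d+2\p_x\Delta^{-1}\big(\p_yd+\p_x(q-\phi)\big)+\Delta\phi-\mb\Delta d=-V\p_xd+N_d,
\end{aligned}
\end{equation}
where
\begin{equation}\label{NN}
\begin{aligned}
N_\phi&=-\dv(\phi\tilde\psi),\\
N_d&=-\Delta\big(\tfrac12|\tilde\psi|^2+\mathsf h(\phi)\big)-\dv\big((\omega+V')\tilde\psi^\perp+2V'\psi_2\mathbf e_1+\tfrac\phi\rho\mathcal V\psi\big)-2\p_x^2\Delta^{-1}(\phi q),\\
N_q&=-\tilde\psi\cdot\nabla q+\mu\Delta(\phi q)+\mu(\rho^{-2}-1)\Delta\omega-\rho^{-3}\nabla^\perp\phi\cdot\mathcal V\psi .
\end{aligned}
\end{equation}

We now diagonalize the linear part. Let $\chi_*=\chi_0(\ell/T^{8/5})$ and
\[
\beta=\frac{k\xi}{2\ell^3}+\frac{\mb\ell\chi_*}2,\qquad z=\frac{\hat d}{i\ell}+i\beta\hat\phi,\qquad
\Lambda=\begin{cases}\max(|k|,|\xi|)^{1/2},&k\ne0,\\ 1+\ell(T+\ell)^{-1/2},&k=0.\end{cases}
\]
Our unknown is
\begin{equation}\label{U}
\U=(U_+,U_-,U_0)=\mathcal M(\hat\phi,\hat d,\hat q):=T^{5/2}\Big(\frac{\hat\phi+z}{2\Lambda},\ \frac{\hat\phi-z}{2\Lambda},\ \hat q-\mu\chi_*\hat d\Big).
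\end{equation}
The correction $-\mu d$ in the last entry comes from \cite{ADM}. Note that
\begin{equation}\label{Lam}
1\lesssim\Lambda\lesssim(1+\ell)^{1/2},\quad \ell/\Lambda\lesssim(TJ)^{1/2},\quad |\beta|\lesssim1,\quad \mu\chi_*\ell\Lambda\lesssim T^{-3/5}.
\end{equation}
Consequently
\begin{equation}\label{inv}
|\hat\phi|+|\hat d|/\ell\lesssim T^{-5/2}\Lambda|\U|,\qquad |\hat q|\lesssim T^{-5/2}|\U| .
\end{equation}

\begin{Lem}\label{diag}
We have $\dot\U=\cL\U+\cN$, where, for a constant $K$,
\begin{equation}\label{L}
\cL=-\operatorname{diag}\big(i\ell+\tfrac\mb2\ell^2,\,-i\ell+\tfrac\mb2\ell^2,\,\mu\ell^2\big)+\mathcal R,\qquad |\mathcal R|\le K\frac{k^2}{\ell^2}+T^{-1/2}\mu\ell^2 ,
\end{equation}
and $\cN=\mathcal M(\hat N_\phi,\hat N_d,\hat N_q)+\cN^V+\cN^\infty$. The last two terms satisfy
\begin{gather}
\cN^V=-ik\int\hat V(\eta-\eta')\big(I+O(|\eta-\eta'|/|k|)\big)\U(k,\eta')\,d\eta',\label{NV}\\
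|\cN^\infty|\lesssim T^{5/2}\ell^2\,1_{\ell\ge T^{8/5}}|(\hat\phi,\hat\psi)|.\notag
\end{gather}
\end{Lem}
\begin{proof}
Let $\ell\le T^{8/5}$. Put $E=\dot\ell/\ell-\mb\ell^2=-2\ell\beta$ and $q^*=\hat q-\mu\hat d$. The linear part of \eqref{pdq} reads
\begin{gather*}
\dot{\hat\phi}=\tfrac E2\hat\phi-i\ell z,\qquad \dot z=\tfrac E2z-i\ell\hat\phi+i\Big(\dot\beta+\frac{E^2}{4\ell}\Big)\hat\phi+\frac{2ik^2}{\ell^3}(\hat q-\hat\phi),\\
\dot q^*=-\mu\ell^2q^*+\mu(\mb-\mu)\ell^2\hat d+2\mu\frac{k\xi}{\ell^2}\hat d+2\mu\frac{k^2}{\ell^2}(\hat q-\hat\phi).
\end{gather*}
Since $\dot\Lambda/\Lambda=\dot\ell/(2\ell)+O(k^2/\ell^2)$, we get $|\mathcal R|\lesssim k^2/\ell^2+\mu|k|\Lambda+\mu^2\ell^3\Lambda$. The inequality $\mu|k|\Lambda\le k^2/\ell^2+\mu^2\ell^2\Lambda^2$ and \eqref{Lam} give \eqref{L}.

For $\ell>T^{8/5}$, the remainder terms containing $\hat q$ obey the same bound, and the others are put into $\cN^\infty$. Finally, $\cN^V$ is the image of the three terms $-V\p_x$. Formula \eqref{NV} follows from $|\p_\xi\mathcal M\,\mathcal M^{-1}|\lesssim1/\ell$ for $k\neq0$, and from $|\eta-\eta'|\le1$.
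\end{proof}

We measure $\U$ with the weights
\[
A_n=\la\zeta\ra^n(1+|k|+|\eta|/T)^{-1/2},\qquad \dd=J^2/T+(G/T)1_{|\tau|<T/G}.
\]
Put $\|f\|_{(n)}=\|A_nf\|$ and, on a time interval,
\[
\|\w\|_{\X_n}=\sup_t\|\w\|_{(n)}+\Big(\int\|\dd^{1/2}\w\|_{(n)}^2dt\Big)^{1/2},\qquad \|\mathbf f\|_{\Y_n}=\Big(\int\|\dd^{-1/2}\mathbf f\|_{(n)}^2dt\Big)^{1/2}.
\]

\subsection{Construction of ansatz}

We call $\zeta$ a \emph{mean frequency} if $k=0$ and $|\eta|\le T/G$, and a \emph{wave frequency} otherwise. Let $\Pi$ be the projection onto wave frequencies. For $j=1,2,3$ set
\[
\cC_j=\{\text{wave frequencies with }|\theta|\le jG/T,\ |\xi|\le jGT\},\qquad \chi=\Pi\,\chi_0(T|\theta|/G)\,\chi_0(|\xi|/GT).
\]
Thus $\chi=1$ on $\cC_1$ and $\chi=0$ outside $\cC_2$. Moreover,
\begin{equation}\label{core}
|\xi|\gtrsim T/G\ \text{ and }\ |\dot\chi|\lesssim|\theta|\ \text{ on }\cC_3,\qquad T\dd\ge G\ \text{ at wave frequencies outside }\cC_1 .
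\end{equation}

The upward and downward acoustic parts of a vector $\w=(w_+,w_-,w_0)$ are defined by
\[
\hat r_\pm[\w]=T^{-5/2}\Lambda\, w_{\pm\sgn\xi}.
\]
The functions $r_\pm[\U]$ are real. For $t_1\le t\le t_3$ the set $\mathcal K=\{k\ne0,\ |\zeta|\le G^{1/2}\}$ lies in $\cC_1$. On this time interval let $R_\pm$ solve the Burgers equations
\begin{equation}\label{Bur}
\dot R_\pm\pm\Big(\p_Y-\big(t+\tfrac1{2t}+\Gamma tR_\pm\big)\p_X\Big)R_\pm=\frac{R_\pm}{2t}+\frac\mb2t^2\p_X^2R_\pm,\qquad R_\pm(t_1)=1_{\mathcal K}r_\pm[\U(t_1)].
\end{equation}
The ansatz $\U^a$ is supported in $\mathcal K$ and is given by
\[
r_\pm[\U^a]=1_{\mathcal K}R_\pm,\qquad U_0^a=1_{\mathcal K}U_0(t_1)\exp\Big(-\mu\int_{t_1}^t\ell^2dt'\Big).
\]

\subsection{Main results}

\begin{Thm}\label{MT}
There are an absolute integer $s$ and constants $\delta,\mu_0,c,C>0$, depending only on $M,P,C_0$, with the following property. If $0<\mu\le\mu_0$ and
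\begin{equation}\label{data}
\epsilon:=\|(\phi,\psi)(0)\|_{H^s}\le\mu^{\frac56-\delta},
\end{equation}
then \eqref{pert} has a unique global solution in $C([0,\infty);H^s)$. For all $t\ge0$,
\begin{gather*}
\|(\phi,\psi_2,\omega)\|_{L^2\cap L^\infty}\le C\mu^{3/5},\qquad \|\nabla(\phi,\psi)\|_{L^2\cap L^\infty}\le C\mu^{3/10},\\
\|(\phi_{\neq},\psi_{\neq})\|\le C\mu^{3/5}e^{-c\mu^{1/3}t}.
\end{gather*}
Moreover, $\|(\phi,\psi_2,\nabla\psi)\|_{L^\infty}\to0$ as $t\to\infty$.
\end{Thm}

\begin{Thm}\label{MT2}
Under the same assumptions, for $t_1\le t\le t_3$ and $j=0,1$,
\begin{equation}\label{approx}
\|\nabla^j(\phi-R_+-R_-,\ \psi_2-R_++R_-)\|_{L^2\cap L^\infty}\le T^{j-2}G^{-1/7}.
\end{equation}
Suppose in addition that $\Gamma\ne0$, as is the case for polytropic gases. Then, on the same interval,
\begin{equation}\label{univ}
\|(\phi,\psi_2)\|_{L^\infty}\le Ct^{-2},\qquad \Gamma\p_y\psi_2\le 6/t .
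\end{equation}
Furthermore, fix $(\phi_*,\psi_*)$ with $H^s$ norm $1$, not independent of $x$, and with $\operatorname{curl}\psi_*+\phi_*=0$. There are $c_*,K_*>0$ such that, for small $\mu$ and $\mu^{5/6}\le\epsilon\le\mu^{5/6-\delta}$, the solution with data $\epsilon(\phi_*,\psi_*)$ satisfies
\begin{equation}\label{lower}
\int_0^{K_*\epsilon^{-2/5}}\|\nabla(\phi,\psi)\|_{L^\infty}dt\ge c_*\,\frac{\epsilon^{6/5}}{\mu}.
\end{equation}
\end{Thm}

\begin{Rem}
For $\epsilon=\mu^{5/6-\delta}$ the right side of \eqref{lower} is $c_*\mu^{-6\delta/5}$. The solution is then far from linear. Linear theory lets the amplitude grow like $\epsilon t^{1/2}$ until $t\approx T$. By \eqref{univ}, the growth stops at $t\approx\epsilon^{-2/5}\ll T$, and afterwards the amplitude obeys a bound independent of both $\epsilon$ and $\mu$.
\end{Rem}

\begin{Rem}
Our $\delta$ is small and $s$ is large, and we do not determine the optimal exponent. As in \cite{LWZ}, no $L^1$ condition is imposed, so the lift-up effect may make $\mathring\psi_1$ grow. Only its derivative is controlled uniformly in time.
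\end{Rem}

The local theory is classical \cite{MNi}, since in the variables $(X,Y)$ the coefficients are bounded on bounded time intervals.

\begin{Thm}[Local existence theorem]\label{LET}
Data in $H^s$ with $\|\phi\|_{L^\infty}$ small give a unique solution of \eqref{pert}, continuous in $H^s$ and with $\psi\in L^2_{\rm loc}H^{s+1}$. It can be continued as long as its $H^s$ norm stays finite and $\|\phi\|_{L^\infty}$ stays small.
\end{Thm}

We work on an interval $[0,t_*]$, with which all time intervals below are intersected. The a priori assumptions are
\begin{gather}
\|(\phi,\psi_2)\|_{L^\infty}+\|\nabla(\phi,\psi)\|_{L^2\cap L^\infty}+\mu\|\nabla^2\psi\|_{L^\infty}\le T^{-1/2},\label{A1}\\
\|\U\|_{\X_{40}[0,t_1]}+\|\U\|_{\X_{10}[0,t_3]}\le G^{1/100},\label{A2}\\
\|(\phi_{\neq},\psi_{\neq})\|_{H^{20}}\le T^{-100}e^{-c_0t/(8T)}\qquad(t>t_3).\label{A3}
\end{gather}
The constant $c_0$ is fixed in Section \ref{sED}.

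\begin{Prop}[A priori estimates]\label{ape}
Under \eqref{data} and \eqref{A1}--\eqref{A3},
\begin{gather}
\|\U\|_{\X_{40}[0,t_1]}\lesssim B,\qquad \|\U\|_{\X_{10}[0,t_3]}\le B^C,\qquad \|\Pi\U-\U^a\|_{\X_{10}[t_1,t_3]}\le G^{-1/6},\label{P1}\\
\|\nabla^j(\phi,\tilde\psi,q)\|_{L^2\cap L^\infty}\le B^CT^{j-2}\qquad(0\le j\le3),\label{P2}\\
\|(\phi_{\neq},\psi_{\neq})\|_{H^{20}}\le T^Ce^{-c_0t/(4T)},\qquad \|\nabla^s(\phi,\psi)\|\lesssim\mu^{-s/2}.\label{P3}
\end{gather}
\end{Prop}

\begin{proof}[\bf Proof of Theorem \ref{MT}]
All derivatives of $V'$ are bounded by $C\|\mathring\omega\|$, so \eqref{P2} improves \eqref{A1}. Next, \eqref{P1} improves \eqref{A2}. Finally, \eqref{P3} improves \eqref{A3} for $t\ge t_3$, because $e^{-c_0B/8}$ is smaller than any power of $\mu$. The norm $\|\psi\|$ stays finite on bounded intervals by \eqref{pert}. Theorem \ref{LET} and a continuity argument give a global solution.

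The first two estimates follow from \eqref{P2}. For the third, multiply the power $1-\vartheta$ of \eqref{P2} with $j=0$ by the power $\vartheta$ of \eqref{P3}, for a small constant $\vartheta$. The convergence as $t\to\infty$ follows from \eqref{P3} and Lemma \ref{zero}.
\end{proof}

It remains to prove Proposition \ref{ape} and Theorem \ref{MT2}. The last bound in \eqref{P3} is proved in Section 6 from \eqref{A1} alone, and we use it from now on.

\section{Estimates on the nonlinear terms and the ansatz}

In Sections 3 and 4 we have $t\le t_3$. On $\ell\ge T^{8/5}$ we have $\la\zeta\ra\lesssim t_3\ell$, and each derivative gains $T^{8/5-3/2}$ against the bound $\mu^{-s/2}=T^{3s/2}$. So for large $s$,
\begin{equation}\label{tail}
\|1_{\ell\ge T^{8/5}}\,\ell^4(\phi,\psi)\|_{(40)}\le T^{-20}.
\end{equation}

If $\zeta=\zeta_1+\zeta_2$, each of $J(\zeta),J(\zeta_1),J(\zeta_2)$ is at most the product of the other two. Also,
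\[
J\lesssim B\la\zeta\ra,\qquad \|\la\zeta\ra^j\hat f\|_{L^1}\lesssim\|f\|_{(j+2)},\qquad A_n(\zeta)\lesssim\la\zeta_1\ra^{1/2}A_n(\zeta_2)\quad\text{if }|\zeta_1|\le|\zeta_2| .
\]
Young's inequality then gives
\begin{equation}\label{prod}
\|J^j(ff')\|_{(n)}\lesssim B\big(\|J^jf\|_{(n)}\|f'\|_{(4)}+\|f\|_{(4)}\|J^jf'\|_{(n)}\big),\qquad j=0,\pm1 .
\end{equation}

\subsection{Estimates on the nonlinear terms}

The field $\tilde\psi$ is recovered from $d$ and $\omega$. Let $\psi^l$ be obtained from the same formula with $\omega$ replaced by $q-\phi$. Then $|\hat\psi^l|\lesssim T^{-5/2}\Lambda|\U|$, and $\tilde\psi-\psi^l$ is a bounded multiplier applied to $\phi q$. The main part of $\cN$ is the bilinear expression
\[
\cQ(\U,\U)=\mathcal M\Big(-\dv(\phi\psi^l),\ -\Delta\big(\tfrac12|\psi^l|^2+(\Gamma-\tfrac32)\phi^2\big),\ -\psi^l\cdot\nabla q\Big)^{\wedge}.
\]
By \eqref{Lam} and \eqref{inv}, its symbol is bounded by $T^{-5/2}\big((\ell/\Lambda)\Lambda_1\Lambda_2+\Lambda_1\ell_2\big)$, where the subscripts refer to the two inputs. With $\kappa=((1+\ell)/T)^{1/2}$, this is at most a constant times
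\begin{equation}\label{symb}
T^{-1}J(\zeta)^{1/2}\kappa(\zeta_1)\kappa(\zeta_2)\min\{J(\zeta_1),J(\zeta_2)\}^{1/2}.
\end{equation}

\begin{Lem}\label{bil}
Let $\cQ'$ be a bilinear operator with symbol bounded by \eqref{symb}, and let $n\in\{10,40\}$. Then $\|\cQ'(\w,\w')\|_{\Y_n}\lesssim\varepsilon\|\w\|_{\X_n}\|\w'\|_{\X_n}$, where

{\rm(a)} $\varepsilon=B^C$ on $[0,t_3]$;

{\rm(b)} $\varepsilon=B^{-3/2}$ on $[0,t_1]$;

{\rm(c)} $\varepsilon=B^CG^{-1/4}$ on $[t_1,t_3]$, provided that wherever the symbol is non-zero, either an input is a mean frequency or one of $\zeta,\zeta_1,\zeta_2$ is a wave frequency outside $\cC_1$.
\end{Lem}
\begin{proof}
By symmetry assume $|\zeta_1|\le|\zeta_2|$. The symbol divided by $(\dd(\zeta)\dd(\zeta_2))^{1/2}$ is bounded by
\[
\frac{J(\zeta)^{1/2}}{(T\dd(\zeta))^{1/2}}\cdot\frac{\kappa(\zeta_2)}{(T\dd(\zeta_2))^{1/2}}\cdot\kappa(\zeta_1)J(\zeta_1)^{1/2}.
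\]
Each of the first two factors is $\lesssim(T\dd)^{-1/4}\le1$. The third is $\lesssim B\la\zeta_1\ra$, and it is $\lesssim B^{-3/2}\la\zeta_1\ra$ for $t\le t_1$. Placing the input $\zeta_1$ in $L^1$ proves (a) and (b).

For (c), a mean input has $\kappa\lesssim G^{-1/2}$. If $\zeta$ or $\zeta_2$ is a wave frequency outside $\cC_1$, we gain $G^{-1/4}$ from \eqref{core}. If $\zeta_1$ is such a frequency, then $\la\zeta_1\ra\gtrsim G/B$, since $t_1\gg T/G$. One more derivative on that input gives the gain.
\end{proof}

\begin{Lem}\label{rem}
We have $\|\cN-\cQ(\U,\U)\|_{\Y_n}\le G^{-1/4}$, for $n=40$ on $[0,t_1]$ and for $n=10$ on $[0,t_3]$.
\end{Lem}
\begin{proof}
The term $\cN^\infty$ is negligible by \eqref{tail}. Let $\mathsf f,\mathsf f'$ stand for components of
\[
T^2(\phi,q,\omega,V',\tilde\psi,\psi^l),\qquad T^4(\phi^2,\phi q,\tilde\psi-\psi^l).
\]
From \eqref{inv}, \eqref{A2}, \eqref{tail} and \eqref{prod} we get
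\[
\|\mathsf f\|_{(6)}\le G,\qquad \|J\mathsf f\|_{(n)}\le G\big(T^{3/10}\|J\U\|_{(n)}+T^{-10}\big).
\]
By \eqref{NN} and \eqref{Lam}, the difference $\mathcal M(\hat N_\phi,\hat N_d,\hat N_q)-\cQ(\U,\U)$ is a sum of bounded multipliers applied to
\begin{equation}\label{low}
T^{-3/2}F(\phi)\,(\nabla/T)^i\mathsf f\,(\nabla/T)^j\mathsf f',\qquad i,j\le2,
\end{equation}
with $F$ smooth. The factor $T^{-3/2}$ is attained by the terms of $N_d$ containing $\omega$, $V'$ or $\phi q$, and by the last term of $N_q$. All other terms carry $T^{-5/2}$.

Since $1+|k|+|\eta|/T\lesssim B(1+\ell)$, the bounds \eqref{inv} and \eqref{tail} give $\|\phi\|_{\mathcal H^n}\le1$. Hence $\|F(\phi)-F(0)\|_{\mathcal H^n}\lesssim1$. By \eqref{prod}, the norm $\|J^{-1}\cdot\|_{(n)}$ of \eqref{low} is at most $G^CT^{-6/5}(\|J\U\|_{(n)}+T^{-10})$. So its $\Y_n$ norm is at most $G^CT^{-1/5}$.

It remains to treat $\cN^V$. The $x$-average of the equation for $\psi_1$ is
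\[
\p_t\mathring\psi_1=-\mathring\psi_2-\mu\p_y\mathring\omega+\big(\psi_2\omega-\tfrac\phi\rho(\mathcal V\psi)_1\big)^{\circ}.
\]
For $k=0$ and $|\eta|\le1$ we have $\Lambda\lesssim1$, so $\|\p_tV\|+\|V'\|\lesssim T^{-5/2}G^{1/100}$. Therefore
\[
\|\hat V\|_{L^1}\lesssim\|V\|^{1/2}\|V'\|^{1/2}\lesssim B^{1/2}G^{1/100}T^{-2}.
\]
In \eqref{NV} we have $|k|\,\dd(k,\eta)^{-1/2}\dd(k,\eta')^{-1/2}\lesssim T^2G^{-1/2}$. Indeed, $|k|\le TJ$ and $T\dd\ge G$ if $|\tau|<T/G$, while $|k|\le GJ$ otherwise. Hence $\|\cN^V\|_{\Y_n}\lesssim B^{1/2}G^{1/50-1/2}$.
\end{proof}

\subsection{Estimates on the initial stage}

For $k\neq0$ we use a multiplier of the type introduced in \cite{BGM}:
\[
g_*=4K\la\tau\ra^{-2}+\tfrac GT1_{|\tau|<T/G}+\tfrac1T1_{|\tau|<T},\qquad m_*=\exp\int_{-\infty}^\tau g_* .
\]
For $k=0$ put $g_*=0$ and $m_*=1$. Then $m_*\approx1$. If $\dot\w=\cL\w+\mathbf f$, then \eqref{L} gives, at each frequency,
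\begin{equation}\label{ghost}
\tfrac d{dt}\big(m_*|\w|^2\big)+\tfrac12(\mu\ell^2+g_*)m_*|\w|^2\le2m_*\re(\mathbf f\cdot\bar\w).
\end{equation}
We have $\mu\ell^2+g_*\gtrsim\dd$ for $k\ne0$, and $\mu\ell^2+1/T\gtrsim\dd$ for $k=0$. Hence, on any interval $[t',t'']$,
\begin{equation}\label{free}
\|\w\|_{\X_n}\lesssim(1+t''/T)\big(\|\w(t')\|_{(n)}+\|\mathbf f\|_{\Y_n}\big).
\end{equation}

Put $\mathsf e=T^{5/2}\epsilon\le B$. On $[0,t_1]$, the estimate \eqref{free} and Lemmas \ref{bil}(b) and \ref{rem} give
\[
\|\U\|_{\X_{40}}\lesssim\mathsf e+B^{-3/2}\|\U\|_{\X_{40}}^2+G^{-1/4}.
\]
Let $\U^{\rm lin}$ solve $\dot\w=\cL\w$ with data $\U(0)$. By continuity in the endpoint of the interval,
\begin{equation}\label{early}
\|\U\|_{\X_{40}[0,t_1]}\lesssim\mathsf e+G^{-1/4},\qquad \|\U-\U^{\rm lin}\|_{\X_{40}[0,t_1]}\lesssim B^{-1/2}\mathsf e+G^{-1/4}.
\end{equation}

\subsection{Estimates on the Burgers waves}

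The reflection $(x,y,\psi)\mapsto-(x,y,\psi)$ exchanges the two families and preserves $\theta$ and $\tau$. It therefore suffices to treat $R_+$. With $t'=t/T\in[B^{-3},B]$, write
\[
R_+=T^{-5/2}t^{1/2}\,\Xi\big(t',\,X+\tfrac12t^2+\tfrac12\log t,\,Y-t\big).
\]
Then \eqref{Bur} becomes
\begin{equation}\label{Xi}
\p_{t'}\Xi-\Gamma t'^{3/2}\Xi\,\Xi_X=\frac{\mb}{2\mu}t'^2\,\Xi_{XX}.
\end{equation}
Here $Y$ is a parameter and $\Xi$ has mean zero in $X$. On $\mathcal K$ we have $\Lambda\approx(|k|t)^{1/2}$, so \eqref{early} gives $\|\Xi(B^{-3})\|_{H^{39}}\lesssim B$.

\begin{Lem}\label{burg}
There is a constant $C_*\ge1$ such that, on $[t_1,t_3]$,
\begin{equation}\label{Ole}
\mp\Gamma t\,\p_XR_\pm\le\frac5{2t},\qquad |\Gamma R_\pm|\le\frac{C_*}{t^2},\qquad \|R_\pm\|_{\mathcal H^{15}}\le B^CT^{-2}.
\end{equation}
Moreover, $\|\U^a\|_{\X_{10}}\le B^C$, and $\|\U^a\|_{(10)}\le T^{-1}$ for $t\ge t_2$.
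\end{Lem}
\begin{proof}
The function $p=-\Gamma\Xi_X$ satisfies
\[
\p_{t'}p-\Gamma t'^{3/2}\Xi p_X-\tfrac\mb{2\mu}t'^2p_{XX}=-t'^{3/2}p^2 .
\]
The function $\frac52t'^{-5/2}$ solves the same equation and exceeds $p$ initially. So $p\le\frac52t'^{-5/2}$, which is the first bound. The second follows because $\Xi$ is periodic with mean zero.

Let $\Xi_j=\p_Y^j\Xi$ and $D(Y)=\sum_{j\le15}\|\Xi_j(B^{-3},\cdot,Y)\|_{H^{15}(\Torus)}$. Then $\|D\|_{L^2\cap L^\infty}\lesssim B$. We prove by induction on $j\le15$ that
\[
\|\Xi_j(t',\cdot,Y)\|_{H^{15}(\Torus)}\le B^CD(Y).
\]
For $j\ge1$,
\[
\p_{t'}\Xi_j-\Gamma t'^{3/2}\p_X(\Xi\,\Xi_j)-\tfrac\mb{2\mu}t'^2\p_X^2\Xi_j=\p_XF_j .
\]
Here $F_j$ is a sum of products of lower derivatives, so $\|F_j\|_{H^{15}}\le B^CD$. The homogeneous equation does not increase the $L^1(\Torus)$ norm, hence $\|\Xi_j\|_{L^1}\le B^CD$. The energy estimate in $H^{15}(\Torus)$ reads
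\[
\tfrac d{dt'}\|\Xi_j\|_{H^{15}}^2+B^{-C}\|\Xi_j\|_{H^{16}}^2\le B^C\big(\|\Xi_j\|_{H^{15}}^2+D^2\big).
\]
Both facts also hold for $j=0$, by the maximum principle and $\|\Xi^2\|_{H^{15}}\lesssim\|\Xi\|_{L^\infty}\|\Xi\|_{H^{15}}$. Interpolating $H^{15}$ between $L^1$ and $H^{16}$ replaces the right side by $B^CD^2$. This completes the induction, and gives the third bound and the bound in $\X_{10}$.

Finally, Poincar\'e's inequality gives $\|\Xi\|\lesssim Be^{-ct'^3}$. For $t'\ge\log T$ this is smaller than any power of $\mu$, and we interpolate with the $H^{15}$ bound. The component $U_0^a$ decays at the same rate.
\end{proof}

\subsection{The equation for the error}

Let $\mathcal B$ be the symmetric bilinear operator with third component zero and
\[
r_\pm[\mathcal B(\w,\w')]=\mp\tfrac\Gamma2\,\chi\p_y\big(\chi r_\pm[\w]\cdot\chi r_\pm[\w']\big).
\]
Its symbol is bounded by \eqref{symb}.

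\begin{Lem}\label{NF}
On $[t_1,t_3]$ there is a correction $\mathbf N$, supported in $\cC_2$ and with $\|\mathbf N\|_{\X_{10}}\le T^{-1}$, such that $\w=\Pi\U-\mathbf N-\U^a$ satisfies
\begin{equation}\label{err}
\dot\w=\cL\w+2\mathcal B(\U^a,\w)+\mathcal B(\w,\w)+\mathbf f,\qquad \|\w(t_1)\|_{(10)}+\|\mathbf f\|_{\Y_{10}}\le G^{-1/5}.
\end{equation}
\end{Lem}
\begin{proof}
\emph{Step 1: reduction to $\cC_2$.} By Lemmas \ref{rem} and \ref{bil}(c) and by \eqref{A2}, $\Pi\cN$ differs from $\chi\cQ(\chi\U,\chi\U)$ by at most $B^CG^{1/50-1/4}$ in $\Y_{10}$.

On $\cC_2$ we may put $\ell=|\xi|$, $\beta=0$, $\phi=r_++r_-$, $\psi^l=(0,r_+-r_-)$ and $\hat q=T^{-5/2}U_0$, and drop $\mu\hat d$ from \eqref{U}. This changes the symbol of $\cQ$ by $O(G^CT^{-2})$, and costs $G^C/T$ in $\Y_{10}$. Apart from the cutoffs $\chi$, the resulting contributions to $\dot r_\pm$ and $\dot q$ are
\[
-\tfrac12\p_y\Big[r_+^2-r_-^2\pm\tfrac12(r_+-r_-)^2\pm(\Gamma-\tfrac32)(r_++r_-)^2\Big]\qquad\text{and}\qquad-(r_+-r_-)\p_yq .
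\]
The terms $r_\pm^2$ in the equation for $r_\pm$ form $\mathcal B(\U,\U)$.

\emph{Step 2: the normal form.} Write $U^{(j)}=U_{j\sgn\xi}$ for $j=\pm1,0$. On $\cC_2$ we have $\cL=-ij\xi+O(G^C/T)$ in these components. By Lemmas \ref{bil}(a) and \ref{rem},
\begin{equation}\label{slow}
\int\big\|1_{\cC_2}(\dot U^{(j)}+ij\xi U^{(j)})\big\|_{(10)}^2dt\le G^C/T .
\end{equation}
Each remaining monomial contributes to $\dot U^{(j)}$ a convolution
\[
\int\mathsf c\,U^{(j_1)}(\zeta_1)U^{(j_2)}(\zeta_2),\qquad |\mathsf c|+T|\dot{\mathsf c}|\le G^C/T .
\]
Its phase $\Phi=j\xi-j_1\xi_1-j_2\xi_2$ is $\pm2\xi$, $\pm2\xi_1$ or $\pm2\xi_2$ in the acoustic equations, and $\pm\xi_1$ in the equation for $q$. By \eqref{core}, $|\Phi|\gtrsim T/G$, and also $|\dot\Phi|\le G^C$.

Let $\mathbf N$ be the sum of these convolutions with $\mathsf c$ replaced by $\mathsf c/(i\Phi)$. This symbol is $O(G^CT^{-2})$, and its time derivative is $O(G^CT^{-3})$. Hence $\|\mathbf N\|_{\X_{10}}\le G^CT^{-2}$. By \eqref{slow}, $\dot{\mathbf N}-\cL\mathbf N$ equals the sum of the monomials up to $G^CT^{-2}$ in $\Y_{10}$. So $\Pi\U-\mathbf N$ solves
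\[
\dot{\mathbf v}=\cL\mathbf v+\mathcal B(\mathbf v,\mathbf v)
\]
up to an error $B^CG^{1/50-1/4}$ in $\Y_{10}$.

\emph{Step 3: the ansatz.} On $\mathcal K$,
\[
\ell\sgn\xi=\eta-kt-\frac k{2t}+O(G^CT^{-2}),\qquad \frac{\dot\Lambda}\Lambda=\frac1{2t}+O(G^CT^{-2}),\qquad \mb\ell^2=\mb k^2t^2+O(G^CT^{-2}),
\]
and $|\mathcal R|\le G^CT^{-3/2}$. In $\mathcal B(\U^a,\U^a)$ the zero mode is a mean frequency, so $\chi$ removes it. Replacing $\p_y$ by $-t\p_X$ there costs $G^C/T$. The truncation to $\mathcal K$ costs $B^CG^{-1/2}$, by the $\mathcal H^{15}$ bound in \eqref{Ole}. Comparing with \eqref{Bur}, we see that $\U^a$ solves the same equation up to $B^CG^{-1/2}$ in $\Y_{10}$.

Subtraction gives \eqref{err}. At $t_1$, the function $\Pi\U-\U^a$ is supported in $|\zeta|\ge G^{1/2}$, so \eqref{early} gives the bound on $\w(t_1)$.
\end{proof}

\section{Estimates on the error in the shock stage}

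The linear term $2\mathcal B(\U^a,\w)$ in \eqref{err} has size $B^C/T$. Gr\"onwall's inequality would lose a factor $e^{B^C}$, which the gain $G^{-1/5}$ cannot compensate. We show that the true loss is only $B^C$.

\subsection{Fourier multipliers}

Put $g=(4K\la\tau\ra^{-2}+G/T)1_{|\tau|<T/G}$ and
\[
m=\exp\Big(-\int_\tau^\infty g\Big)\quad(\tau>0),\qquad m=\exp\Big(\int_{-\infty}^\tau g\Big)\quad(\tau<0).
\]
Then $m\approx1$, and $m=1$ on $\cC_1$ and for $k=0$. Also $\dot m=-gm$ except at $\tau=0$, where $m$ jumps. On $\cC_3$ we have $g\lesssim|\theta|$. Define $b>0$ by
\begin{equation}\label{b}
\frac{\pi+2\arctan b}{\pi-2\arctan b}=\exp\int_\R g\,d\tau .
\end{equation}
Since $\int g\le4\pi K+2$, we have $b\lesssim1$. Let $\sigma_0=4C_*^{1/2}/t$ and, for $\sigma\ge\sigma_0$,
\[
H_\sigma^0=\tfrac12(\theta-b\sigma)^2+\tfrac12\sigma^2\approx\theta^2+\sigma^2,\qquad f_0=\int_{\sigma_0}^\infty\frac{d\sigma}{H^0_\sigma}\approx\frac1{|\theta|+\sigma_0}.
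\]
For $k\ne0$, a change of variables gives $|\theta|f_0=\Psi_{\sgn\tau}(\sigma_0|\tau|)$, where
\[
\Psi_\pm(v)=\int_v^\infty\frac{2\,dv'}{(1\mp bv')^2+v'^2},\qquad \Psi_\pm(0)=\pi\pm2\arctan b,\qquad \frac{|\Psi_\pm'|}{\Psi_\pm}\lesssim\frac1{1+v}.
\]
In particular,
\begin{equation}\label{neutral}
|\theta f_0+\theta^2\p_\theta f_0|\lesssim\sigma_0f_0 .
\end{equation}

On wave frequencies define
\[
\mathsf F=\frac{m\,\Psi_{\sgn\tau}(\sigma_0|\tau|)}{|k|}\quad(k\neq0),\qquad \mathsf F=\frac{f_0\Lambda^2}{\xi^2}\quad(k=0).
\]
On $\cC_3$ both formulas give $\mathsf F=mf_0\Lambda^2/\xi^2$. By \eqref{b}, the jumps of $m$ and $\Psi$ at $\tau=0$ cancel, so $\mathsf F$ is continuous in $t$. For $t_1\le t\le t_3$,
\begin{equation}\label{FF}
\dot{\mathsf F}\le(-g+C/t)\mathsf F,\qquad B^{-C}A_0^2\le\mathsf F\le B^CA_0^2 .
\end{equation}

\subsection{The weighted anti-derivative estimate}

Let $\mathcal A$ be the linear operator with third component zero and
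\[
r_\pm[\mathcal A\w]=\mp m^{-1/2}\chi\p_y\big(\Gamma R_\pm\cdot\chi m^{1/2}r_\pm[\w]\big).
\]

\begin{Prop}\label{key}
Suppose that $\w=\Pi\w$ solves $\dot\w=(\cL+\mathcal A)\w$. Then $\|\w(t'')\|_{(0)}\le B^C\|\w(t')\|_{(0)}$ for $t_1\le t'\le t''\le t_3$.
\end{Prop}
\begin{proof}
\emph{Step 1: the energy.} For each sign put, on $\cC_3$,
\[
a=\Gamma R_\pm,\qquad W=T^{5/2}m^{1/2}\p_y^{-1}r_\pm[\w],\qquad H_\sigma=H^0_\sigma+\chi a\chi .
\]
Here $a$ acts by multiplication, and $H_\sigma$ is self-adjoint. By \eqref{Ole}, $|a|\le\sigma_0^2/16$. Hence $\frac78H^0_\sigma\le H_\sigma\le\frac98H^0_\sigma$. Define
\begin{equation}\label{F}
\mathcal F=\|\mathsf F^{1/2}\w\|^2+\sum_\pm\int_{\sigma_0}^\infty\big\la\big(H_\sigma^{-1}-(H_\sigma^0)^{-1}\big)W,W\big\ra\,d\sigma .
\end{equation}
The second term involves only frequencies in $\cC_2$, and $\mathcal F\approx\|\mathsf F^{1/2}\w\|^2$. By \eqref{FF} and $t_3/t_1=B^4$, it suffices to prove
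\begin{equation}\label{goal}
\dot{\mathcal F}\le C\mathcal F/t .
\end{equation}

To differentiate at a given time, freeze the set $\cC_3$ at that time. It contains the support of $\chi$ at all nearby times. Then $\mathcal F$ is the sum of three parts: the integral of $\mathsf F|\w|^2$ outside $\cC_3$, the integral of $\mathsf F|w_0|^2$ over $\cC_3$, and
\[
\sum_\pm\int_{\sigma_0}^\infty\la H_\sigma^{-1}W,W\ra_{L^2(\cC_3)}\,d\sigma .
\]
Outside $\cC_3$ the operator $\mathcal A$ does not act, and $2|\mathcal R|\le g+\mu\ell^2+1/t$. So \eqref{FF} gives \eqref{goal} for the first part.

On $\cC_3$, the symbols $\mathcal R$, $\mb k^2$ and $\ell-|\xi|(1+\theta^2/2)$ are $O(G^CT^{-3/2})$. They contribute at most $\mathcal F/t$, and we drop them. Then \eqref{goal} for the second part again follows from \eqref{FF}. In the third part we treat the sign $+$; the other sign follows by reflection. On $\cC_3$ the factor $m^{1/2}\Lambda/|\xi|$ has logarithmic derivative $(\theta-g)/2$. Therefore
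\begin{equation}\label{W}
\dot W=-\big(1+\tfrac12\theta^2+\chi a\chi\big)\p_yW+\tfrac\mb2\p_y^2W+\tfrac12(\theta-g)W .
\end{equation}

\emph{Step 2: an identity for each resolvent.} Put $Z=H_\sigma^{-1}W$. Since $\theta\p_y=\p_x$,
\[
\big(1+\tfrac12\theta^2+\chi a\chi\big)\p_y=H_\sigma\p_y+\mathsf D,\qquad \mathsf D=\big(1-\tfrac{1+b^2}2\sigma^2\big)\p_y+b\sigma\p_x .
\]
The vector field $\mathsf D$ has constant coefficients. Integration by parts gives
\begin{gather*}
\re\la H_\sigma\p_yW,Z\ra=\re\la\p_yW,W\ra=0,\qquad 2\re\la\mathsf DW,Z\ra=\la[\mathsf D,H_\sigma]Z,Z\ra=\int(\mathsf Da)|\chi Z|^2,\\
\re\la\p_y^2W,Z\ra=-\la H_\sigma\p_yZ,\p_yZ\ra+\tfrac12\int a_{yy}|\chi Z|^2 .
\end{gather*}
We insert \eqref{W} into $\frac d{dt}\la H_\sigma^{-1}W,W\ra=2\re\la\dot W,Z\ra-\la\dot H_\sigma Z,Z\ra$ and obtain
\begin{equation}\label{id}
\tfrac d{dt}\la H_\sigma^{-1}W,W\ra=-\mb\la H_\sigma\p_yZ,\p_yZ\ra-\int\big(\dot a+\mathsf Da-\tfrac\mb2a_{yy}\big)|\chi Z|^2+\mathcal S_\sigma ,
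\end{equation}
where
\[
\mathcal S_\sigma=\re\la(\theta-g)W,Z\ra-\la\theta^2(\theta-b\sigma)Z,Z\ra-2\re\la a\chi Z,\dot\chi Z\ra .
\]

\emph{Step 3: the shock terms.} Let $p=-t\p_Xa$, so that $a_y=p+\p_Ya$ and $a_x=-p/t$. The Burgers equation \eqref{Bur} yields
\[
-\big(\dot a+\mathsf Da-\tfrac\mb2a_{yy}\big)=\Big[\tfrac12\big(b\sigma+\tfrac1t\big)^2+\tfrac12\sigma^2+a\Big]p-\frac a{2t}+\frac{1+b^2}2\sigma^2\p_Ya+\frac\mb2(\p_y^2-t^2\p_X^2)a .
\]
The bracket is positive and $O(\sigma^2)$, and $p\le5/(2t)$ by \eqref{Ole}. The other three terms are $O(\sigma^2/t)$, $O(\sigma^2B^CT^{-2})$ and $O(B^CT^{-4})$. The whole expression is therefore at most $C\sigma^2/t$. No lower bound on $p$ is needed. So the first two terms on the right of \eqref{id} are at most
\[
C\sigma^2\|Z\|^2/t\lesssim\la H_\sigma^{-1}W,W\ra/t .
\]

\emph{Step 4: the shear terms.} Put $\varrho=(\theta^2+\sigma^2)^{1/2}$, $n_\sigma=\|\varrho^{-1}W\|$ and $Z^0=(H^0_\sigma)^{-1}W$. Then $\int_{\sigma_0}^\infty n_\sigma^2d\sigma\approx\la f_0W,W\ra\lesssim\mathcal F$. Since $H_\sigma\approx\varrho^2$ as forms and $H_\sigma^0(Z-Z^0)=-\chi a\chi Z$,
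\[
\|\varrho Z\|+\|\varrho Z^0\|\lesssim n_\sigma,\qquad \|\varrho^2(Z-Z^0)\|\lesssim\sigma_0^2\|Z\|\lesssim\sigma_0n_\sigma .
\]
Recall that $|\theta-g|+|\dot\chi|\lesssim\varrho$, and note that $|\theta^2(\theta-b\sigma)|\lesssim\varrho^3$. Replacing $Z$ by $Z^0$ in the first two terms of $\mathcal S_\sigma$ thus costs $C\sigma_0n_\sigma^2$. The third term is bounded by $C\sigma_0^2\|Z\|\|\varrho Z\|\lesssim\sigma_0n_\sigma^2$. After the replacement, the integral in $\sigma$ is explicit, and \eqref{neutral} gives
\[
\int_{\sigma_0}^\infty\mathcal S_\sigma\,d\sigma\le\big\la\big((\theta-g)f_0+\theta^2\p_\theta f_0\big)W,W\big\ra+C\sigma_0\mathcal F\lesssim\mathcal F/t .
\]
Finally, the motion of the endpoint $\sigma_0$ contributes $(\sigma_0/t)\la H_{\sigma_0}^{-1}W,W\ra\lesssim\la f_0W,W\ra/t$. This proves \eqref{goal}.
\end{proof}

\begin{Lem}\label{inh}
If $\w=\Pi\w$ solves $\dot\w=(\cL+\mathcal A)\w+\mathbf f$ on $[t_1,t'']\subset[t_1,t_3]$, then
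\[
\|\w\|_{\X_{10}}\le B^C\big(\|\w(t_1)\|_{(10)}+\|\mathbf f\|_{\Y_{10}}\big).
\]
\end{Lem}
\begin{proof}
Let $\mathcal A_{a}$ denote $\mathcal A$ with $\Gamma R_\pm$ replaced by a function $a$. Its kernel is $O\big(TJ(\zeta)^{1/2}J(\zeta')^{1/2}|\hat a(\zeta-\zeta')|\big)$. Hence
\begin{equation}\label{Aa}
\|J^{-j}\mathcal A_a\w\|_{(n)}\lesssim BT\|a\|_{\mathcal H^{n+3}}\|J^{1-j}\w\|_{(n)},\qquad j=0,1 .
\end{equation}

We first prove the lemma with the index $0$ in place of $10$. Let $\w_1$ solve $\dot\w_1=\cL\w_1+\mathbf f$ with the same data as $\w$. It is controlled by \eqref{free}. By \eqref{Aa} and \eqref{Ole},
\[
\int\|\mathcal A\w_1\|_{(0)}dt\le B^C\|\w_1\|_{\X_0}.
\]
Duhamel's formula for $\w-\w_1$ and Proposition \ref{key} then bound $\sup_t\|\w\|_{(0)}$. Next, \eqref{Aa} gives $\|\mathcal A\w\|_{\Y_0}\le B^C\sup_t\|\w\|_{(0)}$, and \eqref{free} bounds $\|\w\|_{\X_0}$.

Now apply $\p_{X,Y}^\nu$ with $|\nu|\le10$. It commutes with $\cL$. Its commutator with $\mathcal A$ is a sum of operators $\mathcal A_a$, with $a$ a derivative of $\Gamma R_\pm$, acting on derivatives of $\w$ of lower order. By \eqref{Aa} and \eqref{Ole}, these terms are bounded in $\Y_0$ by $B^C\|\w\|_{\X_{|\nu|-1}}$. Induction on $|\nu|$ finishes the proof.
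\end{proof}

\subsection{Proof of \eqref{P1} and of Theorem \ref{MT2}}

The operators $2\mathcal B(\U^a,\cdot)$ and $\mathcal A$ differ by the factors $m^{\pm1/2}$, which equal $1$ on $\cC_1$, and by the truncation of $R_\pm$ to $\mathcal K$. Lemma \ref{bil}(c), \eqref{Aa} and \eqref{Ole} give
\[
\|2\mathcal B(\U^a,\w)-\mathcal A\w\|_{\Y_{10}}\le B^CG^{-1/4}\|\w\|_{\X_{10}}.
\]
Applying Lemma \ref{inh} to \eqref{err}, we get
\[
\|\w\|_{\X_{10}}\le B^C\big(G^{-1/5}+G^{-1/4}\|\w\|_{\X_{10}}+\|\w\|_{\X_{10}}^2\big).
\]
By continuity, $\|\w\|_{\X_{10}}\le B^CG^{-1/5}$. This proves the last bound in \eqref{P1}, and shows that $\|\Pi\U\|_{\X_{10}}\le B^C$. For the mean frequencies, \eqref{free} and Lemmas \ref{bil} and \ref{rem} give, on $[t_1,t_3]$,
\[
\|(1-\Pi)\U\|_{\X_{10}}\le B^C\big(1+\|\Pi\U\|_{\X_{10}}^2+G^{-1/4}\|\U\|_{\X_{10}}^2\big)\le B^C .
\]
Together with \eqref{early}, this proves \eqref{P1}. For $t\le t_3$, the bound \eqref{P2} now follows from \eqref{inv} and $J\lesssim B\la\zeta\ra$.

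\begin{proof}[\bf Proof of Theorem \ref{MT2}]
Decompose $\U=\U^a+(\Pi\U-\U^a)+(1-\Pi)\U$. In the norms of \eqref{approx}, the second part contributes $T^{j-2}B^CG^{-1/6}$. The third contributes $T^{j-2}B^CG^{-1/2}$, since $\Lambda\lesssim(T/G)^{1/2}$ at mean frequencies. The first gives $R_+\pm R_-$, up to the errors listed in the proof of Lemma \ref{NF}. The difference $\tilde\psi-\psi^l$ contributes $T^{j-4}B^C$. This proves \eqref{approx}, and \eqref{univ} follows from \eqref{Ole}.

For \eqref{lower} we have $1\le\mathsf e\le B$ and $q(0)=0$. Fix $\zeta$ with $k\ne0$. The coefficients of $\cL$ differ from their values at $\mu=0$ by $o(1)$ in $L^1(0,t_1)$. At $\mu=0$ the third component stays zero and $\mathcal R$ is integrable in time. So for the inviscid solution, $U_\pm\exp(\pm i\int\ell)$ converge as $t\to\infty$. Their limits do not both vanish unless the data vanish at $\zeta$.

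We combine this with the expansions in Step 3 of Lemma \ref{NF}, dominated convergence and \eqref{early}. It follows that, for each family, $\Xi(B^{-3})/\mathsf e$ converges in $H^2$ as $\mu\to0$ to a profile depending only on $(\phi_*,\psi_*)$. At least one of the two profiles is non-zero. For that family there is a value of $Y$ at which, initially,
\[
\|\Xi\|_{L^2(\Torus)}\gtrsim\mathsf e,\qquad \|\Xi_X\|_{L^1(\Torus)}\lesssim\mathsf e .
\]
The second bound persists, since \eqref{Xi} does not increase total variation. By \eqref{Ole}, $|\Xi|\lesssim t'^{-5/2}$. So half of the energy is lost by the time $t'_*=K_*\mathsf e^{-2/5}$, if $K_*$ is large. The energy identity for \eqref{Xi} gives
\[
\mathsf e^2\lesssim\int_{B^{-3}}^{t_*'}t'^2\|\Xi_X\|_{L^2(\Torus)}^2dt'\lesssim\mathsf e^{4/5}\int_{B^{-3}}^{t'_*}t'^{3/2}\|\Xi_X\|_{L^\infty}dt' .
\]
The last integral is at most $\int\|t\p_XR_\pm\|_{L^\infty}dt$, taken over $[t_1,K_*\epsilon^{-2/5}]$. By \eqref{approx} and \eqref{Ole}, this equals $\frac12\int\|\p_y(\phi\pm\psi_2)\|_{L^\infty}dt+o(1)$. Since $\mathsf e^{6/5}=\epsilon^{6/5}/\mu\ge1$, we obtain \eqref{lower}.
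\end{proof}

\section{Estimates for large time}
\subsection{Estimates on zero mode}

Put $q^0=(\mathring\omega+\mathring\phi)/\mathring\rho$ and $U^0=(\mathring\phi,\mathring\psi_2,q^0)$.

\begin{Lem}\label{zero}
For $0\le j\le6$,
\begin{equation}\label{Z}
\sup_{t\ge t_3}\|\p_y^jU^0\|^2+\mu\int_{t_3}^{t_*}\|\p_y^{j+1}U^0\|^2dt\le B^CT^{2j-5}.
\end{equation}
Moreover, $\|U^0\|_{H^3}\le B^CT^{-5/2}$ for $t_3\le t\le T^{11/5}$. If the solution is global, then $\|U^0\|_{W^{1,\infty}}\to0$ as $t\to\infty$.
\end{Lem}
\begin{proof}
For $k=0$ we have $\Lambda\lesssim\la\eta\ra^{1/2}$. So \eqref{P1} gives $\|U^0(t_3)\|_{H^8}\le\epsilon_1:=B^CT^{-5/2}$. In this proof we write $(\phi,\psi,q)$ for $U^0$ and $\p$ for $\p_y$. Averaging \eqref{pert} in $x$ gives
\[
\phi_t+(\rho\psi)_y=0,\qquad \rho(\psi_t+\psi\psi_y)+P(\rho)_y=\mb\psi_{yy},\qquad \rho(q_t+\psi q_y)=\mu\big(q_y+(q-1)\phi_y/\rho\big)_y ,
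\]
up to source terms that are quadratic in the non-zero modes. By \eqref{A3} and Lemma \ref{high}, their $H^8$ norms are at most $T^{-50}e^{-c_0t/(8T)}$. Their total contribution below is smaller than $\epsilon_1^2$, and we omit them from the formulas.

Let $\mathsf L(t)=\|\p U^0\|_{L^\infty}+\mu\|\p^2\psi\|_{L^\infty}$. By \eqref{A1}, $\|U^0\|_{L^\infty}+\mu\mathsf L\lesssim T^{-1/2}$. There are energies $\mathsf E_j\approx\|\p^j(\phi,\psi)\|^2$ and $\mathsf Q_j\approx\|\p^jq\|^2$ such that
\begin{align}
\dot{\mathsf E}_j+c\mu\|\p^{j+1}\psi\|^2&\lesssim1_{j\ge1}\mathsf L\|\p^jU^0\|^2,\label{z1}\\
\tfrac d{dt}\la\p^j\psi,\p^{j+1}\phi\ra+c\|\p^{j+1}\phi\|^2&\lesssim\|\p^{j+1}\psi\|^2+\mu^2\|\p^{j+2}\psi\|^2,\label{z2}\\
\dot{\mathsf Q}_j+c\mu\|\p^{j+1}q\|^2&\lesssim\mu\|\p^{j+1}\phi\|^2+1_{j\ge1}\mathsf L\|\p^jU^0\|^2.\label{z3}
\end{align}
For $j=0$, \eqref{z1} is the physical energy identity, and \eqref{z3} follows by multiplying the third equation by $q$. For $j\ge1$, \eqref{z1} is \eqref{h1} below without the shear terms. Inequality \eqref{z2} follows from the equations and the Moser estimates
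\begin{gather*}
\|\p^{j+1}(\psi^2,\phi\psi,\mathsf h(\phi))\|\lesssim\|U^0\|_{L^\infty}\|\p^{j+1}(\phi,\psi)\|,\\
\|\p^j(\psi_{yy}/\rho)\|\lesssim\|\p^{j+2}\psi\|+\mathsf L\|\p^{j+1}\phi\| .
\end{gather*}
For \eqref{z3} with $j\ge1$, divide the third equation by $\rho$, apply $\p^j$ and test with $\p^jq$. The transport term gives $\mathsf L\|\p^jU^0\|^2$. After one integration by parts, the nonlinear viscous terms are at most $C\mu\|U^0\|_{L^\infty}\|\p^{j+1}(\phi,q)\|^2$.

For constants $0<c_2\ll c_1\ll1$, put
\[
\mathsf G_j=\mathsf E_j+\mu^2\mathsf E_{j+1}+c_1\mu\la\p^j\psi,\p^{j+1}\phi\ra+c_2\mathsf Q_j\gtrsim\|\p^jU^0\|^2 .
\]
Since $\mu\mathsf L\ll1$, we obtain
\begin{equation}\label{z4}
\dot{\mathsf G}_j+c\mu\|\p^{j+1}U^0\|^2\lesssim1_{j\ge1}\mathsf L\|\p^jU^0\|^2 .
\end{equation}
Let $\mathsf A_j$ be the left side of \eqref{Z}, and let $\mathsf K^2=1+\sup_t\mathsf L/\mu$. Then \eqref{z4} gives $\mathsf A_0\lesssim\epsilon_1^2$ and $\mathsf A_j\lesssim\epsilon_1^2+\mathsf K^2\mathsf A_{j-1}$. So $\mathsf A_j\lesssim\epsilon_1^2\mathsf K^{2j}$. As $\mu\mathsf K\le1$, interpolation gives $\mathsf L\lesssim\epsilon_1\mathsf K^{3/2}$. Hence
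\[
\mathsf K\lesssim1+(\epsilon_1/\mu)^2\le B^CT,
\]
which proves \eqref{Z}.

Next, $\mathsf G=\sum_{j\le3}\mathsf G_j$ satisfies $\dot{\mathsf G}\lesssim\mathsf G^{3/2}$. It therefore stays $O(\epsilon_1^2)$ for a time $c/\epsilon_1\gg T^{11/5}$. Finally, for a global solution $\|\p U^0\|^2$ is integrable in time and has bounded derivative. So it tends to zero, and we interpolate with \eqref{Z}.
\end{proof}

The zero mode of $\tilde\psi_1$ has frequencies $|\eta|>1$, so the $H^1$ norm of its $j$-th derivative is at most $C\|\p_y^j\mathring\omega\|$. Thus \eqref{Z} and \eqref{A3} give \eqref{P2} for $t\ge t_3$.

\subsection{Enhanced dissipation for non-zero modes}\label{sED}

Let $t\ge t_2$, and put
\[
\Theta=T^2\|(\phi,\tilde\psi)\|_{L^\infty}+T^{3/2}\|\nabla q\|_{L^\infty}.
\]
We claim that, for any fixed small $\varepsilon_0>0$,
\begin{equation}\label{Ups}
\Theta^2\le\varepsilon_0+T\Upsilon(t),\qquad \Upsilon=0\ \text{ for }t\le T^{11/5},\qquad \int\Upsilon\,dt\le B^CT .
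\end{equation}
On $[t_2,t_3]$, \eqref{inv} gives $\Theta\lesssim\|\kappa J^{1/2}\U\|_{L^1}+o(1)$. This is $o(1)$ by \eqref{P1}, Lemma \ref{burg} and the bound $\kappa\lesssim G^{-1/2}$ at mean frequencies. On $[t_3,T^{11/5}]$ we have $\Theta=o(1)$ by Lemma \ref{zero} and \eqref{A3}. For later times we take
\[
\Upsilon=C_{\varepsilon_0}T^7\|U^0\|^2\|\p_yU^0\|^2+CT^2\|\p_yq^0\|\|\p_y^2q^0\| ,
\]
and the integral bound follows from \eqref{Z}. This proves the claim.

By \eqref{ghost},
\begin{equation}\label{ed1}
\tfrac d{dt}\|m_*^{1/2}\U_{\neq}\|^2+\tfrac cT\|J\U_{\neq}\|^2\le2\re\la m_*\cN_{\neq},\U_{\neq}\ra .
\end{equation}
To bound the non-zero part of a nonlinear term, we subtract the same term evaluated at the zero modes. Each resulting product contains a non-zero mode. We place that factor in $L^2$ and the others in $L^\infty$, using
\[
\|J^j(ff')\|\lesssim\|(f,\nabla f/T)\|_{L^\infty}\|J^jf'\|,\qquad j=0,\pm1 .
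\]
Put $\mathsf t=\|1_{\ell\ge T^{8/5}}\ell^4(\phi_{\neq},\psi_{\neq})\|$. Let $\mathsf f$ be a component of $T^2(\phi,q,\omega,V',\tilde\psi)$. Then \eqref{inv} and \eqref{P2} give
\begin{equation}\label{ed2}
\|\mathsf f_{\neq}\|\lesssim\|J^{1/2}\U_{\neq}\|,\qquad \|J\mathsf f_{\neq}\|\lesssim T^{3/10}\|J\U_{\neq}\|+\mathsf t .
\end{equation}
There are three kinds of terms on the right of \eqref{ed1}.

First, consider $N_\phi$, the first term of $N_d$ and the first term of $N_q$. By \eqref{Lam}, they contribute at most a constant times
\begin{align*}
&T^3\big\|(\phi\tilde\psi,|\tilde\psi|^2,\mathsf h(\phi))_{\neq}\big\|\,\|J^{1/2}\U_{\neq}\|+T^{5/2}\|(\tilde\psi\cdot\nabla q)_{\neq}\|\,\|\U_{\neq}\|\\
&\qquad\lesssim\frac\Theta T\|J\U_{\neq}\|\,\|\U_{\neq}\| .
\end{align*}

Second, the remaining terms of \eqref{NN} have the form \eqref{low}. By \eqref{P2} and \eqref{ed2}, they and $\cN^\infty$ contribute at most
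\[
\big(B^CT^{-6/5}\|J\U_{\neq}\|+T^3\mathsf t\big)\|J\U_{\neq}\| .
\]

Third, we have $|\p_\eta m_*|\lesssim1/|k|$. By \eqref{NV}, the kernel of $m_*\cN^V$ is therefore the skew-adjoint kernel
\[
-ik\,m_*^{1/2}(\eta)\,\hat V(\eta-\eta')\,m_*^{1/2}(\eta')
\]
plus $O(|\widehat{V'}(\eta-\eta')|)$. Its contribution is at most $C\|\mathring\omega\|\|\U_{\neq}\|^2\le B^CT^{-2}\|\U_{\neq}\|^2$.

Choosing $\varepsilon_0$ small, we arrive at
\begin{equation}\label{ed3}
\tfrac d{dt}\|m_*^{1/2}\U_{\neq}\|^2+\tfrac cT\|J\U_{\neq}\|^2\lesssim\Upsilon\|\U_{\neq}\|^2+T^7\mathsf t^2 .
\end{equation}
Let $\mathcal E_{\neq}$ be the energy of Lemma \ref{high}. Then
\[
\mathsf t^2\lesssim T^{-16(s-6)/5}\mathcal E_{\neq},\qquad \|\p_x(\phi,\psi)\|\lesssim\|J\U_{\neq}\|+\mathsf t,
\]
the second bound by \eqref{ed2}. Put
\[
\mathcal G=\|m_*^{1/2}\U_{\neq}\|^2+T^{-31s/10}\mathcal E_{\neq}.
\]
Since $3<31/10<16/5$, for large $s$ the coupling terms in \eqref{ed3} and \eqref{h0} are absorbed. So there is a constant $c_0=c_0(M,P,C_0)>0$ with
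\[
\dot{\mathcal G}\le(-c_0/T+C\Upsilon)\mathcal G .
\]
By \eqref{P1} and Lemma \ref{high}, $\mathcal G(t_2)\le B^C$. By \eqref{Ups}, $C\int_{t_2}^t\Upsilon\le c_0t/(2T)$: the integral vanishes until $t=T^{11/5}$, and afterwards $t/T\ge T^{6/5}\gg B^CT$. Hence $\mathcal G\le T^Ce^{-c_0t/(2T)}$. This gives the first bound in \eqref{P3} for $t\ge t_2$. For $t\le t_2$ it follows from Lemma \ref{high}, since $e^{t_2/T}=T$.

\section{Estimates on higher-order derivatives}

In this section $U=(\phi,\psi)$ and $s\ge30$.

\begin{Lem}\label{high}
Under \eqref{data} and \eqref{A1}, $\|\nabla^sU\|\lesssim\mu^{-s/2}$. Moreover, there is an energy $\mathcal E_{\neq}\approx\|\nabla^{s-2}\p_xU\|^2$ such that
\begin{equation}\label{h0}
\dot{\mathcal E}_{\neq}+c\,\mathcal E_{\neq}\lesssim\mu^{-s-5}\|\p_xU\|^2 .
\end{equation}
\end{Lem}
\begin{proof}
Let $\mathcal D=\p_t+u\cdot\nabla$ and $|\nu|=j\ge1$. Applying $\p^\nu$ to \eqref{pert} gives
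\[
\mathcal D\p^\nu\phi+\rho\dv\p^\nu\psi=F_1,\qquad \mathcal D\p^\nu\psi+\frac{P'(\rho)}\rho\nabla\p^\nu\phi-\frac1\rho\mathcal V\p^\nu\psi=F_2 .
\]
We use the commutator estimate $\|[\p^\nu,f]f'\|\lesssim\|\nabla f\|_{L^\infty}\|\nabla^{j-1}f'\|+\|\nabla^jf\|\|f'\|_{L^\infty}$. It yields
\begin{gather*}
\|(F_1,F_2)\|\lesssim\mathsf L\|\nabla^jU\|+\mu\|\nabla\phi\|_{L^\infty}\|\nabla^{j+1}\psi\|,\\
\mathsf L=1+\|\nabla U\|_{L^\infty}+\mu\|\nabla^2\psi\|_{L^\infty}.
\end{gather*}
The summand $1$ in $\mathsf L$ comes only from the shear terms $[\p^\nu,y\p_x]U$ and $\p^\nu\psi_2\mathbf e_1$. Put
\[
\mathsf E_j=\sum_{|\nu|=j}\int\frac{P'(\rho)}\rho|\p^\nu\phi|^2+\rho|\p^\nu\psi|^2,\qquad \mathsf I_j=\sum_{|\nu|=j-1}\la\p^\nu\psi,\nabla\p^\nu\phi\ra .
\]
Differentiating in time and integrating by parts, we get
\begin{align}
\dot{\mathsf E}_j+c\mu\|\nabla^{j+1}\psi\|^2&\lesssim\mathsf L\|\nabla^jU\|^2,\label{h1}\\
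\dot{\mathsf I}_j+c\|\nabla^j\phi\|^2&\lesssim\|\nabla^j\psi\|^2+\mu^2\|\nabla^{j+1}\psi\|^2+\|\nabla^{j-1}U\|^2\qquad(j\ge2),\notag
\end{align}
where the second line uses $\mathsf L\le2$.

For constants $1\ll K_1\ll K_2$, the energy $\mathcal E=\mathsf E_s+K_1\mathsf I_s+K_2\mathsf E_{s-1}$ is comparable to $\|\nabla^sU\|^2+\|\nabla^{s-1}U\|^2$. It satisfies
\[
\dot{\mathcal E}+c\,\mathcal E+c\mu\|\nabla^{s+1}\psi\|^2\lesssim\|\nabla^s\psi\|^2+\|\nabla^{s-1}U\|^2 .
\]
Interpolate the first term on the right between $\nabla^{s+1}\psi$ and $\nabla\psi$, and the second between $\nabla^sU$ and $\nabla U$. This gives $\dot{\mathcal E}+c\,\mathcal E\lesssim\mu^{-s}\|\nabla U\|^2\le\mu^{-s}$, which proves the first claim.

For \eqref{h0}, repeat the argument with $\p^\nu\p_x$ in place of $\p^\nu$, for $|\nu|=s-2$ and $|\nu|=s-3$. The shear terms preserve this family of derivatives. Every product now contains a factor differentiated in $x$, and the same commutator estimate gives
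\[
\|(F_1,F_2)\|\lesssim\|\nabla^{|\nu|}\p_xU\|+\mu\|\nabla^{|\nu|+1}\p_x\psi\|+\|\nabla U\|_{H^{s-1}}\|\p_xU\|_{W^{2,\infty}}.
\]
The last term is $\lesssim\mu^{-s/2}\|\p_xU\|_{H^4}$. The resulting energy $\mathcal E_{\neq}$ is comparable to $\|\nabla^{s-2}\p_xU\|^2$ by Poincar\'e's inequality in $x$, and
\[
\dot{\mathcal E}_{\neq}+c\,\mathcal E_{\neq}\lesssim\mu^{-s}\|\p_xU\|_{H^4}^2 .
\]
Interpolating $H^4$ between $L^2$ and $H^{s-2}$ gives \eqref{h0}, because $s(s-2)/(s-6)\le s+5$.
\end{proof}

Sections 4 and 5 together with Lemma \ref{high} prove Proposition \ref{ape}. The proofs of Theorems \ref{MT} and \ref{MT2} are complete.

\end{document}
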